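# ON THE EQUILIBRIA OF QUASI-PERIODIC PARABOLIC EQUATIONS IN $\mathbb{R}^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We look for equilibria in $H^1$ of the equation

$$(\mathrm P)\qquad u_t-\Delta u=F(x,u),\qquad x\in\mathbb R^n,$$

when $F$ is analytic and quasi-periodic in $x$. Bounded sets are then in general not admissible, there is no limit problem, and there need be no period. For asymptotically linear and superlinear $F$ of Nehari type we give a necessary and sufficient condition for the existence of positive equilibria, valid in every dimension and for all frequencies and phases. Each of these equilibria is joined to $0$ by a heteroclinic orbit. We also solve $-\Delta u+u=h(x)u^p$ for every subcritical $p$, and we obtain gap solitons of the cubic Schrödinger equation in $\mathbb R^2$ and $\mathbb R^3$. For analytic quasi-periodic coefficients, this carries over to higher dimensions the one-dimensional existence theorem of Serra, Tarallo and Terracini. The main tool is a new result on orders in o-minimal geometry.

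## 1. Introduction

Let $n\ge1$. This paper is about the equilibria in $H^1=H^1(\mathbb R^n)$ of

$$(1.1)\qquad u_t-\Delta u=F(x,u),\qquad x\in\mathbb R^n .$$

Fix a torus $\mathbb T=\mathbb R^N/\mathbb Z^N$ and a linear map $\Omega:\mathbb R^n\to\mathbb R^N$ whose range is dense in $\mathbb T$. For a function $a$ on $\mathbb T$ and a *phase* $\theta\in\mathbb T$, put $a_\theta(x):=a(\theta+\Omega x)$. We take $F(x,u)=-V_\theta(x)u+f_\theta(x,u)$, where $V$ and $f$ are real analytic in the torus variable. Every trigonometric polynomial on $\mathbb R^n$, with arbitrary real frequencies, has the form $V_\theta$. The equilibria are the solutions of

$$(1.2)\qquad -\Delta u+V_\theta u=f_\theta(x,u),\qquad u\in H^1 .$$

Replacing $u$ by $u(\cdot+y)$ replaces $\theta$ by $\theta+\Omega y$. By density and continuity, the spectrum of $-\Delta+V_\theta$ does not depend on $\theta$. Our purpose is to find nontrivial solutions of (1.2) for *every* phase.

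In [12] Prizzi studied (1.1) by means of Rybakowski's extension of the Conley index [13]. That theory applies to *admissible* sets, in which the endpoints of longer and longer orbit segments always have a convergent subsequence. Prizzi showed that bounded subsets of $H^1$ are admissible if $F$ is dissipative for large $|x|$. For asymptotically linear, non-resonant $F$ with $F(x,0)=0$, he deduced that a nontrivial equilibrium and a connecting orbit exist whenever the linear problems at zero and at infinity have different Morse indices. One would like to know what remains of this when the nonlinearity acts throughout the space. A localized state may then slide off to infinity, and admissibility is lost.

Two such situations are classical. If $F$ has a limit as $|x|\to\infty$, one compares with the limit problem [3, 10]. If $F$ is periodic, one translates the sliding state back [1, 5]. In the quasi-periodic case, translating back produces a solution of (1.2) only for some phase over which one has no control.

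For $n=1$ this difficulty was overcome by Serra, Tarallo and Terracini [14], for general almost periodic coefficients, and Pankov [11] extended their result to spectral gaps. The argument is one-dimensional. A state that slides continuously to infinity along a line must pass through almost periods of arbitrary precision, whereas in the plane it can go around them. Spradlin [16] even constructed an almost periodic function of several variables with no local minimum. For $n\ge2$, existence was obtained under a symmetry assumption in [17] and for generic coefficients in [2]. To our knowledge it has remained open even for $-\Delta u+u=h(x)u^3$ in $\mathbb R^2$, with $h$ an arbitrary positive trigonometric polynomial.

We prove the following results, for all $\Omega$ and all $\theta$. No arithmetic, smallness, symmetry or nondegeneracy condition is imposed.

(a) Let $-\Delta+V_\theta$ be positive definite and let $f$ be an analytic nonlinearity of Nehari type, asymptotically linear or superlinear. Then (1.2) has a positive solution if and only if the linear problem at infinity has a negative direction. In that case there are infinitely many positive solutions, and each is the source of a heteroclinic orbit to $0$ (Theorem 3.4 and Corollary 3.5).

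(b) For analytic $h>0$, the equation $-\Delta u+u=h_\theta u^p$ has infinitely many positive solutions for every real subcritical $p>1$ (Theorem 4.2).

(c) For $n\le3$, the equation $-\Delta u+V_\theta u=h_\theta u^3$ has infinitely many solutions whenever $0$ is not in the spectrum of $-\Delta+V_\theta$. So does the defocusing equation, if $0$ also lies above the bottom of the spectrum (Theorem 4.2).

The method is as follows. Let $\phi(\theta)$ be the least energy of a state whose barycenter is pinned at the origin. Local minima of $y\mapsto\phi(\theta+\Omega y)$ correspond to solutions, and near its minimum set $\phi$ is subanalytic. However, that set may miss the leaf $\theta+\Omega\mathbb R^n$. It may also meet other leaves in unbounded continua, so that no perturbation argument is available. In Section 2 we show that a continuous subanalytic function on $\mathbb T$ nevertheless has local minima along every leaf. This is the new ingredient.

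The other ingredients are familiar: barycenter constraints [4], concentration-compactness [10], the Nehari manifold as used in [18], the dual functional of [1], analytic finite-dimensional reduction as in [15], and the analyticity of $u\mapsto u^p$ inside a positive cone, as in [9]. The problem remains open for coefficients that are merely continuous or almost periodic. Non-integer powers combined with a nonconstant $V$ are not covered either.

Throughout, $p>1$ and $(n-2)p<n+2$. We write $u^\pm=\max\{\pm u,0\}$, and $\|\cdot\|$ is the $H^1$ norm.

## 2. A CONDITION FOR THE EXISTENCE OF LOCAL MINIMA

We call a subset of a Euclidean space *definable* if it is globally subanalytic. A map or relation is definable if its graph is. A function on $\mathbb T$ is definable if its lift is definable on $[0,1]^N$, and hence on every bounded cube. The definable sets form an o-minimal structure [6]. It contains the semialgebraic sets and the graphs of analytic functions restricted to compact cubes. We use the following facts from [7].

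(O1) A set described by a first order formula involving definable sets is definable.

(O2) A definable condition on $s>0$ either holds for all small $s$ or fails for all small $s$. A bounded definable curve on $]0,1[$ has a limit as $s\to0$.

(O3) A definable family of nonempty sets has a definable selection.

(O4) Definable sets have a dimension, which is at most $0$ exactly for finite sets. It is invariant under definable bijections and additive under products, and the dimension of a finite union is the largest of the dimensions. If $S\ne\emptyset$, then $\dim(\overline S\setminus S)<\dim S$. If all fibers of $S\subset Y\times Y'$ over $Y$ have dimension at most $k$, then $\dim S\le\dim Y+k$.

(O5) If a definable set $S\subset\mathbb R^N$ has empty interior, there is $v\neq0$ such that every line parallel to $v$ meets $S$ in a finite set (the good directions lemma, [7, Ch. 7]).

**Definition 2.1.** *Let $\preceq$ be a total preorder on $S\subset\mathbb R^N$, that is, a transitive relation for which any two elements are comparable. Let $\Gamma\subset\mathbb R^N$ be finite. A point $y\in S$ is* $\Gamma$-minimal *if $y\preceq y+\gamma$ for every $\gamma\in\Gamma$ such that $y+\gamma\in S$.*

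We need only preorders induced by real functions, but the induction below produces more general ones.

**Proposition 2.2.** *Let $\preceq$ be a definable total preorder on a nonempty bounded definable set $S\subset\mathbb R^N$. For every finite $\Gamma\subset\mathbb R^N$ there is a $\Gamma$-minimal point.*

*Proof.* We use induction on $\dim S$. If $S$ has a least element there is nothing to prove, and this covers the case $\dim S=0$. So assume it has none. For $a\in S$ put $S_a:=\{y\in S: y\preceq a\}$. These sets are infinite and nested. Hence

$$Z:=\bigcap_{a\in S}\overline{S_a}$$

is nonempty, compact and definable. We claim that

$$(2.1)\qquad \dim Z<\dim S_a\qquad\text{for every }a\in S.$$

Let $d:=\dim S_a$. Since $Z\setminus S_a\subset\overline{S_a}\setminus S_a$, it suffices to bound the dimension of $Y:=Z\cap S_a$, which we may assume nonempty. Given $y\in Y$, choose $a'$ strictly below $y$. Then

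$$\{y'\in Y: y\preceq y'\}\subset\overline{S_{a'}}\setminus S_{a'},$$

and the right-hand side has dimension at most $d-1$. So the set $\{(y,y')\in Y^2:y\preceq y'\}$ has dimension at most $\dim Y+d-1$. This set and its transpose cover $Y^2$. Therefore $2\dim Y\le\dim Y+d-1$, which proves (2.1).

Put $r(a):=\sup_{y\in S_a}\operatorname{dist}(y,Z)$. This function is definable and nondecreasing. It is positive by (2.1), and its infimum is $0$ by compactness. By (O3) there is a definable curve $\sigma:\,]0,1[\,\to S$ with $r(\sigma(s))<s$. For each $a\in S$ we then have $\sigma(s)\in S_a$ as soon as $s<r(a)$. Let $y_0:=\lim_{s\to0}\sigma(s)$, and define

$$S':=\{z\in\mathbb R^N:\ \text{for every }a\in S,\ \ \sigma(s)+z\in S_a\text{ for all small }s\}.$$

Here the range of $s$ may depend on $a$ and $z$. The set $S'$ is definable and contains $0$. Moreover $y_0+S'\subset Z$, so $S'$ is bounded and $\dim S'<\dim S$.

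For $z,z'\in S'$, write $z\preceq'z'$ if $\sigma(s)+z\preceq\sigma(s)+z'$ for all small $s$. By (O1) and (O2), this is a definable total preorder. By induction it has a $\Gamma$-minimal point $z$.

Let $\gamma\in\Gamma$. If $z+\gamma\in S'$, then $\sigma(s)+z\preceq\sigma(s)+z+\gamma$ for small $s$. If $z+\gamma\notin S'$, then by (O2) there is $a\in S$ such that $\sigma(s)+z+\gamma\notin S_a$ for all small $s$. On the other hand, $\sigma(s)+z\in S_a$ for small $s$. So $\sigma(s)+z+\gamma$ is either outside $S$ or above $\sigma(s)+z$. Since $\Gamma$ is finite, $\sigma(s)+z$ is $\Gamma$-minimal in $S$ for small $s$. $\square$

The next step turns one minimal point into an open set of them.

**Proposition 2.3.** *If, in Proposition 2.2, $S$ has nonempty interior, then so does the set $M$ of $\Gamma$-minimal points.*

*Proof.* The set $M$ is definable. Suppose its interior is empty, and choose $v$ for $M$ as in (O5). The set

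$$S^*:=\{z:\ z+sv\in S\text{ for all small }s>0\}$$

is nonempty, bounded and definable. Order it by declaring $z\preceq^*z'$ if $z+sv\preceq z'+sv$ for all small $s>0$. Proposition 2.2 gives a $\Gamma$-minimal point $z\in S^*$.

Let $\gamma\in\Gamma$. If $z+\gamma\in S^*$, then $z+sv\preceq z+sv+\gamma$ for small $s$. Otherwise $z+sv+\gamma\notin S$ for small $s$. Hence $z+sv\in M$ for all small $s>0$, contrary to the choice of $v$. $\square$

We can now prove the main result of this section.

**Theorem 2.4.** *Let $\phi:\mathbb T\to\mathbb R$ be continuous and definable, and let $\epsilon,R>0$. Then there is $\ell>0$ with the following property. For every $\theta\in\mathbb T$, every ball of radius $\ell$ in $\mathbb R^n$ contains a point $y$ such that*

$$\phi_\theta(y)<\inf\phi+\epsilon\qquad\text{and}\qquad\phi_\theta(y)\le\phi_\theta(y')\quad\text{whenever }|y'-y|\le R .$$

*Proof.* The function $\psi(\theta):=\min\{\phi_\theta(x):x\in[0,R]^n\}$ is continuous and definable, and $\inf\psi=\inf\phi$. The set

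$$S:=\{\theta\in[0,1[^N:\ \psi(\theta)<\inf\phi+\epsilon\}$$

has nonempty interior. Order it by the values of $\psi$. Let $\Gamma$ be the finite set of points of $]-1,1[^N$ that are congruent modulo $\mathbb Z^N$ to some $R\Omega k$, with $k\in\{-1,0,1\}^n$.

Proposition 2.3 yields a nonempty open set $O\subset\mathbb T$ such that

$$\psi(\theta)<\inf\phi+\epsilon,\qquad\psi(\theta)\le\psi(\theta+R\Omega k)\qquad\text{for }\theta\in O,\ k\in\{-1,0,1\}^n .$$

Indeed, the second inequality is automatic when the representative of $\theta+R\Omega k$ is not in $S$. So, for $\theta\in O$, a minimum point of $\phi_\theta$ on $[0,R]^n$ is also a minimum point on $[-R,2R]^n$.

By density and compactness there is $\ell'$ such that the sets $O-\Omega x$, $|x|\le\ell'$, cover $\mathbb T$. Thus, for any $\theta$, every closed ball of radius $\ell'$ contains a point $x$ with $\theta+\Omega x\in O$. It suffices to take $\ell>\ell'+R\sqrt n$. $\square$

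*Remark.* In particular, every real analytic quasi-periodic function on $\mathbb R^n$ has local minima. By [16], this is false for almost periodic functions.

In the applications, definability comes from an analytic Fredholm equation.

**Corollary 2.5.** *Let $\phi:\mathbb T\to\mathbb R\cup\{+\infty\}$ be upper semicontinuous, with finite infimum $c$. Let $E,E'$ be Banach spaces and let $\mathcal U\subset\mathbb T\times E$ be open. Let $\Psi:\mathcal U\to E'$ and $e:\mathcal U\to\mathbb R$ be analytic, and let $\mathcal K\subset\Psi^{-1}(0)$ be compact. Assume that:*

*(i) $D\Psi$ is a Fredholm operator at every point of $\mathcal K$;*

*(ii) $\phi(\theta)\le e(\theta,z)$ whenever $\Psi(\theta,z)=0$;*

*(iii) for every neighborhood of $\mathcal K$ there is $\delta>0$ such that, if $\phi(\theta)<c+\delta$, that neighborhood contains a zero $(\theta,z)$ of $\Psi$ with $e(\theta,z)=\phi(\theta)$.*

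*Then the conclusion of Theorem 2.4 holds for $\phi$.*

*Proof.* Apply the Lyapunov–Schmidt reduction at a point of $\mathcal K$. It represents a neighborhood of this point in $\Psi^{-1}(0)$ as the image, under an analytic map, of the zero set of finitely many analytic functions in a small closed finite-dimensional cube. Finitely many such neighborhoods cover $\mathcal K$. The image $\Sigma\subset\mathbb T\times\mathbb R$ of their union under $(\theta,z)\mapsto(\theta,e(\theta,z))$ is compact and definable.

By (ii) and (iii), for small $\delta>0$ we have

$$\tilde\phi(\theta):=\min\{\phi(\theta),c+\delta\}=\min\big(\{t:(\theta,t)\in\Sigma\}\cup\{c+\delta\}\big).$$

So $\tilde\phi$ is definable and lower semicontinuous. It is also upper semicontinuous, because $\phi$ is. Apply Theorem 2.4 to $\tilde\phi$ with $\epsilon<\delta$. $\square$

## 3. ASYMPTOTICALLY LINEAR AND SUPERLINEAR EQUATIONS

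In this section $V$ is analytic and

$$(3.1)\qquad\inf\sigma(-\Delta+V_\theta)>0 .$$

The norms $\|u\|_\theta^2:=\int(|\nabla u|^2+V_\theta u^2)$ are then uniformly equivalent to the $H^1$ norm.

Let $\tilde f$ be real analytic in a neighborhood of $\mathbb T\times[0,\infty[$. Put $f(\theta,s):=\tilde f(\theta,s)$ for $s\ge0$ and $f(\theta,s):=0$ for $s<0$. Write $P(\theta,s):=\int_0^sf(\theta,t)\,dt$ and $H:=\frac12sf-P$. We assume that

$$(3.2)\qquad \tilde f(\theta,0)=\partial_s\tilde f(\theta,0)=0,\qquad|\partial_sf(\theta,s)|\le C(1+|s|^{p-1}),$$

$$(3.3)\qquad\partial_s(f/s)>0\ \text{ for }s>0,\qquad\lim_{s\to\infty}H(\theta,s)=\infty .$$

Examples are $h(\theta)s^3$ for $n\le3$, $h(\theta)s^2$ for $n\le5$, and the saturable nonlinearity $h(\theta)s^3/(1+k(\theta)s^2)$ for all $n$. Here $h,k$ are positive and analytic.

Let $\alpha(\theta):=\lim_{s\to\infty}f(\theta,s)/s\in\,]0,\infty]$. The condition for existence is

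$$(3.4)\qquad\|w\|_\theta^2<\int\alpha_\theta w^2\quad\text{for some }\theta\in\mathbb T\text{ and some }0\le w\in H^1 .$$

It is automatic if $\alpha\equiv\infty$. If $\alpha$ is bounded, it says that $-\Delta+V_\theta-\alpha_\theta$ has negative spectrum. A positive solution $w$ of (1.2) satisfies (3.4), because $f/s<\alpha$. So the condition is necessary, and we assume it until Theorem 3.4.

By (3.2), for every $\epsilon>0$ we have $|\partial_sf|\le\epsilon+C_\epsilon|s|^{p-1}$. By (3.3), $H$ is strictly increasing for $s\geq 0$, and so it tends to infinity uniformly in $\theta$. Define

$$I_\theta(u):=\tfrac12\|u\|_\theta^2-\int P_\theta(x,u),\qquad G_\theta(u):=I_\theta'(u)u,\qquad\mathcal N_\theta:=\{u\ne0:G_\theta(u)=0\}.$$

The functional $I_\theta$ is $C^2$, and its nonzero critical points are positive solutions of (1.2). For $u\in\mathcal N_\theta$ one has

$$(3.5)\qquad I_\theta(u)=\max_{t\ge0}I_\theta(tu)=\int H_\theta(x,u),\qquad G_\theta'(u)u=-\int_{\{u>0\}} u^3\,\partial_s(f/s)_\theta(x,u)<0 .$$

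Also $\|u^+\|_{L^{p+1}}\ge\rho$, with $\rho>0$ independent of $\theta$ and $u$. Thus $\mathcal N_\theta$ is a closed $C^1$ manifold, and local minimizers of $I_\theta$ on it are critical points.

By monotone convergence, (3.4) gives $I_\theta(tw)<0$ for large $t$. Hence some $\mathcal N_\theta$ is nonempty, and

$$c:=\inf_{\theta}\,\inf_{\mathcal N_\theta}I_\theta\in\,]0,\infty[ .$$

We shall use three standard facts.

*Lions' lemma* [10]. A bounded sequence in $H^1$ that does not tend to $0$ in $L^{p+1}$ has a subsequence whose suitable translates converge weakly to a nonzero limit.

*Ekeland's principle* [8]. Let a $C^1$ functional be bounded below on a closed set defined by finitely many independent $C^1$ constraints. A point whose value is within $\eta$ of the infimum can be moved by at most $\sqrt\eta$, without raising the value, so that the Lagrange multiplier rule holds with an error at most $\sqrt\eta$.

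*Elliptic regularity.* Solutions of $|\Delta u|\le C(|u|+|u|^p)$ that are bounded in $H^1$ are bounded in $W^{1,\infty}$. In particular they vanish at infinity, and for them convergence in $H^1$ implies uniform convergence.

Next we introduce a barycenter. Let $\langle x\rangle:=(1+|x|^2)^{1/2}$ and

$$b(x):=x/\langle x\rangle,\qquad B(u):=\int b\,u^2\in\mathbb R^n .$$

For $0\neq u\in L^2$, the function $y\mapsto\int(\langle x-y\rangle-\langle x\rangle)u^2\,dx$ is coercive and has positive definite Hessian. Its minimum point $\beta(u)$ depends continuously on $u$ and is characterized by $B(u(\cdot+\beta(u)))=0$. Put

$$\mathcal M_\theta:=\{u\in\mathcal N_\theta:B(u)=0\},\qquad\phi(\theta):=\inf_{\mathcal M_\theta}I_\theta .$$

Translation gives

$$(3.6)\qquad\phi_\theta(y)=\inf\{I_\theta(u):u\in\mathcal N_\theta,\ \beta(u)=y\}.$$

In particular $\inf\phi=c$. If $u\in\mathcal M_\theta$ and $\theta'$ is near $\theta$, then by (3.5) we have $tu\in\mathcal M_{\theta'}$ for some $t$ near $1$. So $\phi$ is upper semicontinuous.

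**Lemma 3.1.** *If $u_j\in\mathcal N_{\theta_j}$ and $I_{\theta_j}(u_j)$ is bounded, then $(u_j)$ is bounded in $H^1$.*

*Proof.* We argue as in [18]. Suppose $\|u_j\|\to\infty$ and put $v_j:=u_j/\|u_j\|_{\theta_j}$. If $v_j^+\to0$ in $L^{p+1}$, then $I_{\theta_j}(u_j)\ge I_{\theta_j}(tv_j)\to t^2/2$ for every $t>0$, which is impossible. Otherwise, after passing to a subsequence and translating, $v_j^+$ converges almost everywhere to a nonzero function. Then $u_j\to\infty$ on a set of positive measure. By (3.5) and Fatou's lemma the energy tends to infinity, again a contradiction. $\square$

**Proposition 3.2.** *If $u_j\in\mathcal M_{\theta_j}$ and $I_{\theta_j}(u_j)\to c$, then a subsequence of $(\theta_j,u_j)$ converges in $\mathbb T\times H^1$. Consequently*

$$K:=\{(\theta,u):u\in\mathcal M_\theta,\ I_\theta(u)=c\}$$

*is nonempty and compact, and it consists of positive solutions.*

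*Proof.* Apply Ekeland's principle on $\mathcal N_{\theta_j}$, and then Lemma 3.1 and Lions' lemma. Along a subsequence we obtain points $y_j$, phases $\vartheta_j:=\theta_j+\Omega y_j\to\vartheta$, and functions $w_j\in\mathcal N_{\vartheta_j}$ such that

$$w_j-u_j(\cdot+y_j)\to0,\qquad I_{\vartheta_j}(w_j)\to c,\qquad I'_{\vartheta_j}(w_j)-\mu_jG'_{\vartheta_j}(w_j)\to0 .$$

Moreover $w_j\to w$ weakly and almost everywhere, with $w^+\ne0$.

By (3.5) and Fatou's lemma, $\limsup G'_{\vartheta_j}(w_j)w_j<0$. Testing with $w_j$ therefore gives $\mu_j\to0$, so $I'_{\vartheta_j}(w_j)\to0$. It follows that $w_j^-\to0$ and that $w$ is a nonzero critical point of $I_\vartheta$. Hence

$$c\le\int H_\vartheta(x,w)\le\liminf\int H_{\vartheta_j}(x,w_j)=c .$$

Since $H\geq 0$, this implies $H_{\vartheta_j}(x,w_j)\to H_\vartheta(x,w)$ in $L^1$.

Suppose that $w_j\not\to w$ in $L^{p+1}$. Lions' lemma, applied to $w_j-w$, gives $|z_j|\to\infty$ such that, along a subsequence, $w_j(\cdot+z_j)$ has a nonzero, nonnegative weak limit. Then $H_{\vartheta_j}(x,w_j)$ has integral bounded away from zero on balls of a fixed radius centered at $z_j$. This contradicts convergence in $L^1$.

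So $w_j\to w$ in $L^{p+1}$. For every $\epsilon>0$ we get

$$\|w_j-w\|_\vartheta^2=\int\big(f_{\vartheta_j}(x,w_j)-f_\vartheta(x,w)\big)(w_j-w)+o(1)\le C\epsilon+o(1).$$

Thus $u_j(\cdot+y_j)\to w$ in $H^1$. Finally, $-y_j=\beta(u_j(\cdot+y_j))\to\beta(w)$. So $(y_j)$ converges, and hence so does $(\theta_j,u_j)$. $\square$

Near the lowest level, the pinned problem is compact as well.

**Proposition 3.3.** *If $\phi(\theta)$ is sufficiently close to $c$, then it is attained. Every minimizer $u$ satisfies, for some $\lambda\in\mathbb R^n$,*

$$(3.7)\qquad-\Delta u+(V_\theta+\lambda\cdot b)u=f_\theta(x,u),\qquad B(u)=0 .$$

*As $\phi(\theta)\to c$, the multiplier $\lambda$ tends to $0$ and the distance of $(\theta,u)$ from $K$ tends to $0$.*

*Proof.* On $\mathcal M_\theta$ we have $G'_\theta(u)u<0$ and $B'(u)u=0$, and $(\lambda\cdot b)u\ne0$ for $\lambda\neq0$. So the constraints are independent. Ekeland's principle gives a minimizing sequence $u_j\in\mathcal M_\theta$ with

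$$I'_\theta(u_j)+(\lambda_j\cdot b)u_j-\mu_jG'_\theta(u_j)\to0\quad\text{in }H^{-1}.$$

Let $\eta>0$ be small. If $\phi(\theta)$ is close enough to $c$, Proposition 3.2 shows that $(\theta,u_j)$ is within $\eta$ of $K$ for large $j$. Near $K$ we have

$$G'_\theta(u)u\le-c_1,\qquad\|(\lambda\cdot b)u\|_{H^{-1}}\ge c_1|\lambda|$$

for some $c_1>0$, while $I'_\theta(u)$ is small. Testing with $u_j$ gives $\mu_j\to0$. Consequently $\limsup|\lambda_j|$ is as small as we please when $\eta$ is small.

Along a subsequence, $\lambda_j\to\lambda$ and $u_j\rightharpoonup u$, where $u$ solves the differential equation in (3.7). Put $v_j:=u_j-u$. Since $K$ is compact, we may assume that $\limsup\|v_j\|\le2\eta$. Subtracting the equations and testing with $v_j$, we find

$$\|v_j\|_\theta^2\le(|\lambda|+\epsilon)\int v_j^2+C_\epsilon\int\big(|u|^{p-1}+|v_j|^{p-1}\big)v_j^2+o(1).$$

Here $\int|u|^{p-1}v_j^2\to0$, because $v_j\rightharpoonup0$. Also $\int|v_j|^{p+1}\le C\eta^{p-1}\|v_j\|^2$ for large $j$. Fixing first $\epsilon$ and then $\eta$ small, we conclude that $v_j\to0$. So $u$ is a minimizer. The same estimates of the multipliers apply to any minimizer. $\square$

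We come to the first existence theorem.

**Theorem 3.4.** *Assume (3.1), (3.2) and (3.3). If (3.4) fails, then (1.2) has no positive solution for any $\theta$. If (3.4) holds, then (1.2) has infinitely many positive solutions for every $\theta$.*

*More precisely, given $\epsilon,R>0$, there is $\ell>0$ with the following property. For every $\theta$ and every ball of radius $\ell$, there is a positive solution $u$ such that $\beta(u)$ lies in that ball, $I_\theta(u)<c+\epsilon$, and $u$ minimizes $I_\theta$ on*

$$\{v\in\mathcal N_\theta:|\beta(v)-\beta(u)|\le R\}.$$

*Proof.* Necessity was noted above. For sufficiency we verify the hypotheses of Corollary 2.5.

Fix $r>\max\{n,2\}$ and put $X:=H^1\cap L^\infty$ and $Y:=L^2\cap L^r$, so that $X\subset Y$. By (3.1) and local elliptic estimates, $A_\theta:=(-\Delta+V_\theta)^{-1}$ is bounded from $Y$ to $X$. The map $\theta\mapsto V_\theta\in L^\infty$ is analytic, so a Neumann series shows that $A_\theta$ is analytic in $\theta$.

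By elliptic regularity, $\mathcal K:=\{(\theta,0,u):(\theta,u)\in K\}$ is compact in $\mathbb T\times\mathbb R^n\times X$. On a small neighborhood $\mathcal U$ of $\mathcal K$ define

$$\Psi(\theta,\lambda,u):=\Big(u-A_\theta\big[\tilde f_\theta(x,u)-(\lambda\cdot b)u\big],\ B(u)\Big)\in X\times\mathbb R^n .$$

Let $e(\theta,\lambda,u)$ be given by the formula for $I_\theta(u)$, with $\tilde f$ in place of $f$. For every $M$, the function $\tilde f/s$ has a bounded holomorphic extension to a complex neighborhood of $\mathbb T\times[0,M]$. The same holds for the primitive of $\tilde f$ divided by $s^2$. Hence $\Psi$ and $e$ are analytic.

At a point of $\mathcal K$, the derivative in $u$ of the first component of $\Psi$ is

$$w\mapsto w-A_\theta\big[\partial_sf_\theta(x,u)\,w\big].$$

The coefficient $\partial_sf_\theta(x,u)$ is bounded and vanishes at infinity. By Rellich's theorem and interpolation, multiplication by it is compact from $X$ to $Y$. This proves (i).

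Let $(\theta,\lambda,u)\in\mathcal U$ be a zero of $\Psi$. If $\mathcal U$ is small, then $|\lambda|$ and $\|u^-\|_\infty$ are small. Testing the equation with $u^-$ and using (3.1) and (3.2), we get $u^-=0$. Thus $u$ is a nonzero solution of (3.7). Testing with $u$ and using $B(u)=0$ shows that $u\in\mathcal M_\theta$. This proves (ii).

Conversely, the minimizers of Proposition 3.3 are nonnegative when $\lambda$ is small, again by testing with $u^-$. By elliptic regularity they approach $\mathcal K$ in the topology of $X$. This proves (iii).

Corollary 2.5 now gives points $y$ at which $\phi_\theta(y)<c+\epsilon$, and which minimize $\phi_\theta$ within distance $R$. We may assume $\epsilon$ small. By Proposition 3.3, the infimum in (3.6) is then attained at some $u$, and $u$ has the stated minimizing property. Since $\beta$ is continuous, $u$ is a local minimizer on $\mathcal N_\theta$. Hence it is a positive solution. $\square$

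*Remark.* These equilibria are bounded in $H^1$, while their barycenters are unbounded. So large balls of $H^1$ are indeed not admissible.

Finally, we obtain the connecting orbits.

**Corollary 3.5.** *Assume (3.1)–(3.4), and let $u$ be a positive solution of (1.2). Then (1.1) has a solution $U(t)$, $t\in\mathbb R$, which is nonincreasing in $t$ and satisfies $U(-\infty)=u$ and $U(+\infty)=0$ in $H^1$.*

*Proof.* If $w$ is a nonzero equilibrium with $0\le w\le u$, then $w>0$ and

$$\int\Big(\frac{f_\theta(x,u)}u-\frac{f_\theta(x,w)}w\Big)uw=0 .$$

By (3.3), $w=u$. So $0$ and $u$ are the only equilibria in the order interval $[0,u]$.

For $\frac12<s<1$, the function $su$ is a supersolution. The solution $U_s$ starting from it therefore decreases to $0$. Choose $t_s$ with $\|U_s(t_s)\|_{L^2}=\frac12\|u\|_{L^2}$. By continuous dependence, $t_s\to\infty$ as $s\to1$.

By parabolic estimates and domination by $u$, a subsequence of $U_s(t_s+\cdot)$ converges to a nonincreasing full solution $U$, with $0\le U\le u$ and $\|U(0)\|_{L^2}=\frac12\|u\|_{L^2}$. Its limits in $L^2$ at $\mp\infty$ are equilibria, so they are $u$ and $0$. Parabolic smoothing gives convergence in $H^1$. $\square$

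## 4. POWER NONLINEARITIES AND SPECTRAL GAPS

We now consider

$$(4.1)\qquad-\Delta u+V_\theta u=\kappa\,h_\theta|u|^{p-1}u,\qquad u\in H^1,$$

where $\kappa=\pm1$, the functions $V$ and $h$ are analytic, and $h>0$. Put $L_\theta:=\kappa(-\Delta+V_\theta)$. In place of (3.1) we assume

$$(4.2)\qquad0\notin\sigma(L_\theta),\qquad\sigma(L_\theta)\,\cap\,]0,\infty[\;\ne\emptyset .$$

The second condition is automatic for $\kappa=1$. In any case it is necessary for a nontrivial solution, as one sees by testing (4.1) with $u$.

The energy may now be strongly indefinite, so we pass to the dual problem. Write

$$q:=\frac{p+1}p,\qquad s^{[a]}:=|s|^{a-1}s,\qquad\omega:=h^{1/(p+1)},\qquad T_\theta g:=\omega_\theta L_\theta^{-1}(\omega_\theta g).$$

The operator $T_\theta:H^{-1}\to H^1$ is symmetric, bounded, and analytic in $\theta$. Recall that $L^q\subset H^{-1}$. Define

$$J_\theta(g):=-\int g\,T_\theta g,\qquad\mathcal S:=\{g:\|g\|_{L^q}=1\},\qquad\mathcal M:=\Big\{g\in\mathcal S:\int b\,|g|^q=0\Big\},$$

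and let $\phi(\theta):=\inf_{\mathcal M}J_\theta$. This function is continuous. Translation gives

$$(4.3)\qquad\phi_\theta(y)=\inf\{J_\theta(g):g\in\mathcal S,\ \beta(|g|^{q/2})=y\}.$$

By (4.2), $\inf\phi=-\mu_0$ for some $\mu_0>0$.

**Proposition 4.1.** *The set $K:=\{(\theta,g):g\in\mathcal M,\ J_\theta(g)=-\mu_0\}$ is nonempty and compact. If $\phi(\theta)$ is sufficiently close to $-\mu_0$, then it is attained. For every minimizer $g$, the function $v:=T_\theta g$ solves*

$$(4.4)\qquad v=T_\theta\big((v/m)^{[p]}\big),\qquad\int|v/m|^{p+1}=1,\qquad\int b\,|v/m|^{p+1}=0,$$

*where $m:=\mu+\lambda\cdot b$, with $\mu=-\phi(\theta)$ and some $\lambda\in\mathbb R^n$. As $\phi(\theta)\to-\mu_0$, we have $\lambda\to0$, and $(\theta,g)$ approaches $K$.*

*Proof.* Let $g_j\in\mathcal M$ and $J_{\theta_j}(g_j)\to-\mu_0$. Apply Ekeland's principle on $\mathcal S$, which changes $g_j$ by $o(1)$. We obtain

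$$v_j:=T_{\theta_j}g_j=\mu_0\,g_j^{[1/p]}+o(1)\quad\text{in }L^{p+1}.$$

The sequence $(v_j)$ is bounded in $H^1$ and does not tend to $0$ in $L^{p+1}$. After translating and passing to a subsequence, $\theta_j\to\theta$ and $v_j\rightharpoonup v\ne0$. By Rellich's theorem, $g_j\rightharpoonup g:=(v/\mu_0)^{[p]}$, and $v=T_\theta g$. Hence

$$\mu_0\|g\|_{L^q}^q=\int g\,T_\theta g\le\mu_0\|g\|_{L^q}^2 .$$

Since $q<2$, this gives $\|g\|_{L^q}\ge1$. So the convergence is strong. As in Proposition 3.2, continuity of the barycenter shows that the translations converge. Thus the original sequence has a convergent subsequence.

Now fix $\theta$ with $\phi(\theta)$ close to $-\mu_0$. The functions $g^{[1/p]}$ and $b_ig^{[1/p]}$, $1\le i\le n$, are linearly independent for $g\in\mathcal M$, and uniformly so near $K$. Ekeland's principle on $\mathcal M$ gives a minimizing sequence, close to $K$, with

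$$v_j:=T_\theta g_j=(\mu_j+\lambda_j\cdot b)\,g_j^{[1/p]}+o(1).$$

Testing with $g_j$ shows that $\mu_j\to\mu:=-\phi(\theta)$. Since $T_\theta g=\mu_0g^{[1/p]}$ on $K$, the $\lambda_j$ are small. Along a subsequence, $\lambda_j\to\lambda$ and $v_j\rightharpoonup v$, and

$$g_j=(v_j/m)^{[p]}+o(1)\quad\text{in }L^q.$$

So $v$ satisfies the first equation in (4.4).

Put $w_j:=v_j-v$. As in Proposition 3.3, closeness to $K$ makes $\limsup\|w_j\|$ small. Also $|v|^{p-1}w_j\to0$ in $L^q$. Therefore

$$\|w_j\|\le C\,\|v_j^{[p]}-v^{[p]}\|_{L^q}+o(1)\le C\|w_j\|^p+o(1).$$

This forces $w_j\to0$, so $g_j$ converges to a minimizer. The argument for the multipliers applies to any minimizer. $\square$

We end with the second existence theorem.

**Theorem 4.2.** *Assume (4.2) and one of the following:*

*(a) $p$ is an odd integer;*

*(b) $V\equiv1$ and $\kappa=1$, with $p$ any subcritical exponent.*

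*Then, for every $\theta$, equation (4.1) has infinitely many nontrivial solutions. In case (b) they can be taken positive.*

*Proof.* We apply Corollary 2.5 with $E=\mathbb R\times\mathbb R^n\times X$, for a space $X$ chosen below. Let $\Psi(\theta,\mu,\lambda,v)$ consist of the differences between the two sides of the three equations (4.4). Put

$$e:=-\mu,\qquad\mathcal K:=\{(\theta,\mu_0,0,T_\theta g):(\theta,g)\in K\}.$$

A zero of $\Psi$ near $\mathcal K$ gives $g:=(v/m)^{[p]}\in\mathcal M$, with

$$J_\theta(g)=-\int m\,|g|^q=-\mu .$$

So (ii) holds. It remains to check analyticity, the compactness of $\mathcal K$, and conditions (i) and (iii).

In case (a) take $X=H^1$. The map $v\mapsto v^p$ is a bounded polynomial from $H^1$ to $L^q$, so $\Psi$ is analytic. Multiplication by $v^{p-1}$ is compact from $H^1$ to $L^q$, which gives (i). The compactness of $\mathcal K$ and condition (iii) follow from Proposition 4.1.

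In case (b), $T_\theta$ has a positive kernel, so $J_\theta(|g|)<J_\theta(g)$ if $g$ changes sign. Thus all minimizers have constant sign. We retain only the nonnegative ones, also in the definition of $K$. Put

$$W(x):=(1+|x|)^{-(n-1)/2}e^{-|x|}.$$

Let $X$ be the space of continuous functions with finite norm $\sup|v|/W$. Let $Y_a$ be the space of those with finite norm $\sup e^{a|x|}|g|$.

The fundamental solution of $1-\Delta$ is positive, integrable, and comparable to $W$ for $|x|\ge1$. Consequently $(1-\Delta)^{-1}$ is bounded from $Y_a$ to $X$ for $a>1$. Moreover, $(1-\Delta)^{-1}g$ is bounded below by a positive multiple of $W$ whenever $0\le g\not\equiv0$.

This operator is in fact compact from $Y_a$ to $X$. Cutting off $g$ outside a large ball produces an error that is uniformly small in $Y_{a'}$, for $1<a'<a$. For data supported in a fixed ball, Ascoli's theorem gives locally uniform convergence of a subsequence of the solutions. Comparison with the fundamental solution outside that ball turns this into convergence in $X$. It follows that $T_\theta:Y_a\to X$ is compact, and it is analytic in $\theta$.

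Consider a sequence of nonnegative minimizers as in Proposition 4.1, with $\phi(\theta_j)\to-\mu_0$. Along a subsequence, the functions $u_j:=v_j/\omega_{\theta_j}$ converge in $H^1$. They solve

$$-\Delta u_j+u_j=m_j^{-p}h_{\theta_j}u_j^p,$$

so they converge uniformly, and they vanish at infinity uniformly in $j$. By the maximum principle, $u_j\le C_ae^{-a|x|}$ for every $a<1$. Choose $a$ with $ap>1$. Then $(v_j^p)$ is bounded in $Y_{ap}$, so $(v_j)$ converges in $X$. This proves (iii) and the compactness of $\mathcal K$.

The function $v_0$ at any point of $\mathcal K$ lies between two positive multiples of $W$. The binomial expansion of

$$v^p=v_0^p\,\big(1+(v-v_0)/v_0\big)^p$$

shows that $v\mapsto v^p$ is analytic from a neighborhood of $v_0$ in $X$ to $Y_p$. The same expansion applies to the integrals in (4.4). So $\Psi$ is analytic, and (i) follows from the compactness of $T_\theta$.

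In both cases, Corollary 2.5, formula (4.3) and Proposition 4.1 give local minimizers $g$ of $J_\theta$ on $\mathcal S$ whose barycenters form a relatively dense subset of $\mathbb R^n$. Each of them satisfies $T_\theta g=\mu g^{[1/p]}$ with $\mu>0$. Then

$$u:=\mu^{-p/(p-1)}\,\omega_\theta^{-1}\,T_\theta g$$

solves (4.1), and it is positive in case (b). The density $|g|^q$ is proportional to $h_\theta|u|^{p+1}$. Hence minimizers with different barycenters give different solutions. $\square$

*Remark.* Take $p=3$, $n\in\{2,3\}$, and a trigonometric polynomial $V_\theta$, for instance a quasicrystalline optical lattice. Theorem 4.2 shows that $i\psi_t=-\Delta\psi+V_\theta\psi-|\psi|^2\psi$ has standing waves $e^{-i\tau t}u(x)$, with $0\ne u\in H^1$, for every real $\tau\notin\sigma(-\Delta+V_\theta)$.

## References

[1] S. Alama and Y. Y. Li, *Existence of solutions for semilinear elliptic equations with indefinite linear part*, J. Differential Equations 96 (1992), 89–115.

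[2] F. Alessio, P. Caldiroli and P. Montecchiari, *Genericity of the existence of infinitely many solutions for a class of semilinear elliptic equations in $\mathbb R^N$*, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 27 (1998), 47–68.

[3] A. Bahri and P.-L. Lions, *On the existence of a positive solution of semilinear elliptic equations in unbounded domains*, Ann. Inst. H. Poincaré Anal. Non Linéaire 14 (1997), 365–413.

[4] V. Benci and G. Cerami, *Positive solutions of some nonlinear elliptic problems in exterior domains*, Arch. Rational Mech. Anal. 99 (1987), 283–300.

[5] V. Coti Zelati and P. H. Rabinowitz, *Homoclinic type solutions for a semilinear elliptic PDE on $\mathbb R^n$*, Comm. Pure Appl. Math. 45 (1992), 1217–1269.

[6] L. van den Dries, *A generalization of the Tarski–Seidenberg theorem, and some nondefinability results*, Bull. Amer. Math. Soc. 15 (1986), 189–193.

[7] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge University Press, 1998.

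[8] I. Ekeland, *On the variational principle*, J. Math. Anal. Appl. 47 (1974), 324–353.

[9] E. Feireisl and F. Simondon, *Convergence for semilinear degenerate parabolic equations in several space dimensions*, J. Dynam. Differential Equations 12 (2000), 647–673.

[10] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The locally compact case, part 2*, Ann. Inst. H. Poincaré Anal. Non Linéaire 1 (1984), 223–283.

[11] A. Pankov, *Gap solitons in almost periodic one-dimensional structures*, Calc. Var. Partial Differential Equations 54 (2015).

[12] M. Prizzi, *On admissibility for parabolic equations in $\mathbb R^n$*, Fund. Math. 176 (2003), 261–275.

[13] K. P. Rybakowski, *The Homotopy Index and Partial Differential Equations*, Springer, 1987.

[14] E. Serra, M. Tarallo and S. Terracini, *On the existence of homoclinic solutions for almost periodic second order systems*, Ann. Inst. H. Poincaré Anal. Non Linéaire 13 (1996), 783–812.

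[15] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983), 525–571.

[16] G. S. Spradlin, *An almost periodic function of several variables with no local minimum*, Rend. Istit. Mat. Univ. Trieste 28 (1996).

[17] G. S. Spradlin, *An elliptic partial differential equation with a symmetrical almost periodic term*, Calc. Var. Partial Differential Equations 9 (1999), 233–247.

[18] A. Szulkin and T. Weth, *Ground state solutions for some indefinite variational problems*, J. Funct. Anal. 257 (2009), 3802–3822.
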